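\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Az}{\mathbb A}
\newcommand{\Cz}{\mathbb C}
\newcommand{\Qz}{\mathbb Q}
\newcommand{\Rz}{\mathbb R}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ve}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\vol}{\operatorname{vol}}

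\begin{document}
\title[Non-escape of mass]{Non-escape of mass for Siegel modular forms and for automorphic forms of Arthur type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
Let $G$ be a connected semisimple group over $\Qz$. We show that the $L^2$-mass of a Hecke eigenform on $G$ decays exponentially in the cusps, with constants independent of the form, if its Satake parameters at a sparse set of primes are close to those predicted by Arthur. Non-tempered parameters are allowed. Together with the endoscopic classification, this rules out escape of mass for holomorphic Siegel cusp forms of every degree.

Each cusp carries a family of isometries indexed by the primes, as in the Toeplitz algebra of an $ax+b$-semigroup. We prove an operator version of the fact that a twisted truncated Euler product is small compared with the untwisted one. It takes the place of the multiplicativity of Fourier coefficients, which is not available for general groups.
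\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected semisimple group over $\Qz$ which is isotropic, so that $X=G(\Qz)\bs G(\Az)$ has finite volume but is not compact. A cusp form $\phi$ of norm one defines a probability measure $|\phi|^2dx$ on $X$. Arithmetic quantum unique ergodicity concerns the weak limits of these measures along sequences of Hecke eigenforms. Since $X$ is not compact, such a limit could have total mass less than one. The problem of \emph{escape of mass} is to show that this does not happen.

For the modular surface the problem was solved by Soundararajan \cite{So}, which completed the theorem of Lindenstrauss \cite{Li}. He proved a uniform inequality for the mean square of a Hecke-multiplicative function. The method has been extended to $\GL_2$ over number fields \cite{Za}, \cite{SS}, and by de Faveri and Shem-Tov to a congruence quotient of hyperbolic $4$-space \cite{dFS}. The question for groups of higher rank is raised by Silberman and Venkatesh in \cite[\S6.3]{SV}. A prominent case is that of holomorphic Siegel cusp forms of degree $n$ and growing weight, whose equidistribution was conjectured by Cogdell and Luo \cite{CL}. For $n=1$ this is the theorem of Holowinsky and Soundararajan \cite{HS}. For $n=2$ it has been proved for Saito--Kurokawa lifts, assuming the generalized Riemann hypothesis \cite{JLS}.

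We show in Theorem \ref{siegel} that there is no escape of mass for Siegel cusp forms of any degree $n$. For a Hecke eigenform of norm one on $\Sp_{2n}(\Zz)$, the part of Siegel's fundamental domain where $\det\operatorname{Im}Z>T$ has mass at most $CT^{-\delta}$. Here $C$ and $\delta>0$ depend only on $n$. Theorem \ref{classical} gives such a bound for all cuspidal eigenforms with regular algebraic infinitesimal character on $\Sp_{2n}$ and on split $\SO_{2n+1}$. The constants depend on the level only through its number of prime factors.

Both results come from Theorem \ref{main}, which holds for every $G$. It imposes no condition on the archimedean component of $\phi$. Its hypothesis is a weak form of the Ramanujan--Arthur conjecture, required only at a sparse set of primes. In particular, that conjecture implies non-escape of mass on every congruence quotient.

The idea of the proof comes from the work of Cuntz, Deninger and Laca \cite{CDL} on the Toeplitz algebra of the $ax+b$-semigroup of a number ring. To prove uniqueness of the KMS states in the critical interval, they restrict to finitely many primes, where a state can be computed from Euler products. They then show that the product twisted by a class character is negligible compared with the untwisted one \cite[Theorem 6.6]{CDL}. In section \ref{cusp} we attach to each cusp of $X$ isometries $s_p$ similar to theirs. A Hecke eigenform satisfies a linear recurrence in each $s_p^*$. We twist by the characters $e^{i\tau h}$, where $h$ is the height in the cusp. The resulting estimate, Theorem \ref{twist}, shows that the mass of an eigenform cannot be concentrated in a window of heights, even after multiplication by $e^{\nu h}$ for small $\nu>0$. On the other hand, if the mass decayed slowly, a convex weight would produce such a window.

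The estimate needs a lower bound for the roots of the recurrences. The classical recurrences, which come from Andrianov's factorization of Hecke polynomials \cite{An}, \cite{He}, have very small roots when the form is not tempered. This happens already for Saito--Kurokawa lifts. In section \ref{rec} we remove these roots. The underlying fact, that spherical representations of Arthur type are dual to tempered ones, goes back to \cite{KL} and \cite{BM}. We give a short direct proof of the version we need.

We mention two limitations. First, for Maass forms on a general group the hypothesis of Theorem \ref{main} is not known, and we do not settle the problem for them. Second, section \ref{sie} uses Arthur's classification \cite{Ar}, and so inherits its dependence on the twisted weighted fundamental lemma; see \cite{AG} for a discussion. The other sections are independent of \cite{Ar}.

The proof of Theorem \ref{twist} and a list of notations are given in the appendices.

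\section{The isometries attached to a cusp}\label{cusp}

Fix a minimal parabolic $\Qz$-subgroup $P_0$, a maximal $\Qz$-split torus $A_0\subset P_0$, and the corresponding set $\Delta$ of simple roots. Fix a maximal compact subgroup $K=\prod K_v$ with $G(\Az)=P_0(\Az)K$ and with $K_p=G(\Zz_p)$ for almost all $p$. Let $H:G(\Az)\to\mathfrak a_0$ be the usual map, given by $e^{\chi(H(bk))}=|\chi(b)|_\Az$ for $b\in P_0(\Az)$, $k\in K$ and rational characters $\chi$ of $P_0$. We normalize Haar measure by $\vol(X)=1$.

For $\beta\in\Delta$ let $P_\beta$ be the maximal standard parabolic subgroup whose Levi factor has simple roots $\Delta\setminus\{\beta\}$. Given $c_0>0$, put
\begin{align*}
\fS&=\{g\in G(\Az): \beta'(H(g))\ge -c_0\ \text{ for all }\beta'\in\Delta\},\\
\fS^\beta&=\{g\in G(\Az): \beta'(H(g))\ge -c_0\ \text{ for all }\beta'\in\Delta\setminus\{\beta\}\}.
\end{align*}
By reduction theory \cite{Go}, \cite[\S2.1]{Fr}, we can choose $c_0$, and then $t_1\ge0$, such that the following hold.
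\begin{itemize}
\item[Ra:] $G(\Az)=G(\Qz)\fS=P_\beta(\Qz)\fS^\beta$ for each $\beta$.
\item[Rb:] If $\gamma\in G(\Qz)$, if $g,\gamma g\in\fS$, and if $\beta(H(g))$ and $\beta(H(\gamma g))$ both exceed $t_1$, then $\gamma\in P_\beta(\Qz)$.
\item[Rc:] The image $X_t$ in $X$ of $\{g\in\fS:\beta(H(g))\le t\text{ for all }\beta\in\Delta\}$ is compact.
\end{itemize}
The sets $X_t$ exhaust $X$. The image of $X_t$ in the associated locally symmetric space lies in a ball of radius $O(1+t)$ about a fixed point.

Now fix $\beta$ and write $P=P_\beta=MU$ and $Y=P(\Qz)\bs G(\Az)$. Choose a cocharacter $z$ of $A_0$ which is central in $M$ and satisfies $\langle\beta,z\rangle>0$. Then $\det\Ad(z(a))|_{\operatorname{Lie}U}=a^\kappa$ for an integer $\kappa\ge1$. We define the \emph{height} in the cusp $P$ by
$$
h(g)=\frac{1}{\langle\beta,z\rangle}\Big(\sup\big\{\beta(H(\gamma g)):\gamma\in P(\Qz),\ \gamma g\in\fS^\beta\big\}-t_1\Big).
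$$
The supremum is finite. Indeed, $\beta$ is the sum of a multiple of a character of $P$ and a combination of the other simple roots with non-positive coefficients. Thus $h$ is a measurable right $K$-invariant function on $Y$.

\begin{lemma}\label{height}
The height has the following properties.
\begin{itemize}
\item[(a)] $h(uz(a)g)=h(g)+\log|a|_\Az$ for $u\in U(\Az)$ and $a\in\Az^\times$.
\item[(b)] The projection $Y\to X$ is injective on $\{h>0\}$.
\item[(c)] $\vol\{h>t\}\le e^{-t}$ for $t\ge0$.
\item[(d)] For $t\ge t_1$, each point of $X\setminus X_t$ is, for some $\beta$, the image of a point of $Y$ with $h>(t-t_1)/\langle\beta,z\rangle$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $\gamma\in P(\Qz)$ we have $\gamma uz(a)\in U(\Az)z(a)\gamma$. Hence $H(\gamma uz(a)g)=H(\gamma g)+(\log|a|_\Az) z$. The simple roots other than $\beta$ vanish on $z$, so the condition $\gamma g\in\fS^\beta$ is unaffected.

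(b) A point with $h>0$ has a representative $g\in\fS$ with $\beta(H(g))>t_1$. Now apply Rb.

(c) By (a), we may compute volumes on $U(\Az)P(\Qz)\bs G(\Az)$. There, left translation by $z(e^t)\in G(\Rz)$ maps $\{h>0\}$ onto $\{h>t\}$ and multiplies the measure by $e^{-\kappa t}$. By (b), the volume of $\{h>0\}$ is at most $1$.

(d) follows from Ra and the definition of $X_t$.
\end{proof}

We discard the finitely many primes at which $G$ is not reductive over $\Zz_p$, or $K_p\ne G(\Zz_p)$, or one of the chosen cocharacters $z$ does not extend over $\Zz_p$. A remaining prime is called \emph{good} if $G$ splits over $\Qz_p$. By Chebotarev's theorem the good primes have positive density.

Let $p$ be good and put $z_p=z(p)\in G(\Qz_p)$. Then $P(\Zz_p)=M(\Zz_p)U(\Zz_p)$, and $z_pU(\Zz_p)z_p^{-1}\subset U(\Zz_p)$. Every element of $G(\Az)$ can be written as $gbk$, where $g$ has trivial component at $p$, $b\in P(\Qz_p)$ and $k\in K_p$. For a right $K_p$-invariant function $\Phi$ on $Y$ we set
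\begin{align}
(s_p\Phi)(gbk)&=p^{-\kappa/2}\,\Phi(gbz_p^{-1}),\notag\\
(s_p^*\Phi)(gbk)&=p^{\kappa/2}\int_{U(\Zz_p)}\Phi(gbuz_p)\,du,\label{sp}
\end{align}
where $U(\Zz_p)$ has measure one. These expressions do not change if $b$ is multiplied on the right by an element of $P(\Zz_p)$. So they again define right $K_p$-invariant functions on $Y$. The integral is a finite sum.

Given a set $\cS$ of good primes, let $\cH$ be the space of functions in $L^2(Y)$ which are right $K_p$-invariant for all $p\in\cS$.

\begin{lemma}\label{iso}
Let $p\in\cS$.
\begin{itemize}
\item[(a)] $s_p$ is an isometry of $\cH$, and $s_p^*$ is its adjoint.
\item[(b)] If $l\in\cS$ and $l\ne p$, then $s_p$ commutes with $s_l$ and $s_l^*$.
\item[(c)] For every function $f$ on $\Rz$ one has $s_p^*\big(f(h)\Phi\big)=f(h-\log p)\,s_p^*\Phi$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $S\subset\cS$ be finite, and write $\Az^S$ for the adeles away from $S$. Put
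$$
Y_S=P(\Qz)\bs\Big(G(\Az^S)\times\prod_{p\in S}P(\Qz_p)\Big),
$$
using left Haar measure on each $P(\Qz_p)$. By the Iwasawa decomposition, restriction identifies $\cH$ with a closed subspace of $L^2(Y_S)$ consisting of $\prod_{p\in S}P(\Zz_p)$-invariant functions. Let $\delta_P(b)=|\det\Ad(b)|_{\operatorname{Lie}U}|_p$. The formula
$$
(\varrho(b)\Phi)(y)=\delta_P(b)^{-1/2}\Phi(yb)
$$
defines commuting unitary representations of the groups $P(\Qz_p)$, $p\in S$, on $L^2(Y_S)$. Since $\delta_P(z_p)=p^{-\kappa}$, the operators $s_p$ and $s_p^*$ are the restrictions to $\cH$ of $\varrho(z_p^{-1})$ and $E_p\varrho(z_p)$. Here $E_p$ is the projection onto the $U(\Zz_p)$-invariant vectors. This proves (a) and (b).

In \eqref{sp} we have $buz_p\in U(\Qz_p)z_pb$. Lemma \ref{height} (a) therefore gives $h(gbuz_p)=h(gb)-\log p$, which proves (c).
\end{proof}

\section{Recurrence relations for parameters of Arthur type}\label{rec}

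Let $\check G$ be the complex dual group of $G$, with maximal torus $\check T$ and Weyl group $W$. We put $d=|W|$. A function $\phi\in L^2(X)$ which is right $K_p$-invariant and an eigenfunction of the spherical Hecke algebra at a good prime $p$ has a Satake parameter $\alpha$. This is a semisimple conjugacy class in $\check G$.

\begin{definition}
Let $\eta\ge0$. We say that $\alpha$ is \emph{of Arthur type up to $\eta$} if it has a representative
$$
\alpha=c\,p^{\xi_0/2}
$$
of the following form. The triple $(\xi_+,\xi_0,\xi_-)$ is an $\mathfrak{sl}_2$-triple in $\operatorname{Lie}\check G$, possibly zero. The element $c\in\check G$ is semisimple and centralizes the triple. All eigenvalues of $\Ad(c)$ have absolute value at most $p^\eta$.
\end{definition}

Arthur's conjectures \cite{Ar0} predict that this holds with $\eta=0$ throughout the discrete spectrum. The condition is invariant under $\alpha\mapsto\alpha^{-1}$, so the convention for Satake parameters does not matter.

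Fix a good prime $p$. Choose a split maximal torus $T\subset M$ and a Borel subgroup $T\subset B\subset P$, both over $\Zz_p$. Then $z$ is a dominant cocharacter of $T$, that is, a dominant weight of $\check T$. Let $\cA$ be the ring of regular functions on $\check T$, with basis $e^\lambda$. For $\alpha\in\check T$ and $\theta\in\cA$ put
$$
\Lambda_\alpha(\theta)=\Big(\sum_{w\in W}w\Big(\theta\prod_{\gamma>0}\frac{1-p^{-1}e^{-\gamma}}{1-e^{-\gamma}}\Big)\Big)(\alpha),
$$
where $\gamma$ runs through the positive roots of $\check G$. The sum over $W$ lies in $\cA$, so this is defined for every $\alpha$.

\begin{lemma}\label{koszul}
Let $\alpha$ be of Arthur type up to $\eta$. There is a monic polynomial $R$ of degree $d$, all of whose roots have absolute value at least $p^{-\eta\kappa/2}$, such that $\Lambda_\alpha(\theta R(e^z))=0$ for all $\theta\in\cA$.
\end{lemma}

\begin{proof}
Let $\cB=\check G/\check B^-$ be the flag variety, so that the cotangent space at the base point has weights $-\gamma$, $\gamma>0$. Let $\cL_\lambda$ be the homogeneous line bundle with weight $\lambda$ at that point. By Weyl's character formula,
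$$
\Lambda_\alpha(e^\lambda)=\sum_{j,m}(-p^{-1})^j(-1)^m\operatorname{tr}\big(\alpha\mid H^m(\cB,\Omega^j\otimes\cL_\lambda)\big).
$$
We apply the Lefschetz fixed point formula \cite[\S5.11]{CG}. Let $C$ be a component of the fixed point set $\cB^\alpha$. For an equivariant bundle $E$ on $C$ put $\ch_\alpha E=\sum_\zeta\zeta\ch(E_\zeta)$, where the $E_\zeta$ are the eigenbundles of $\alpha$. The assignment $e^\lambda\mapsto\ch_\alpha(\cL_\lambda|_C)$ extends to a ring homomorphism $r_C:\cA\to H^*(C,\Cz)$. The formula gives
\begin{equation}\label{lef}
\Lambda_\alpha(\theta)=\sum_C\int_C r_C(\theta)\,k_C\,t_C,\qquad k_C=\sum_j(-p^{-1})^j\ch_\alpha(\Omega^j|_C),
\end{equation}
with classes $t_C$ that do not depend on $\theta$.

Consider the vector field on $\cB$ generated by $\xi_-$. We have $\Ad(\alpha)\xi_-=p^{-1}\xi_-$. Hence contraction with this vector field maps the $p^j\zeta$-eigenbundle of $\Omega^j|_C$ to the $p^{j-1}\zeta$-eigenbundle of $\Omega^{j-1}|_C$. If the vector field has no zero on $C$, the resulting Koszul complex is exact for each $\zeta$, and so $k_C=0$.

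Suppose that it has a zero on $C$, corresponding to a Borel subalgebra $\mathfrak b$. Then $\xi_-$ lies in the nilradical of $\mathfrak b$. Let $\zeta_C$ be the scalar by which $\alpha$ acts on $\cL_z|_C$. The bundle $\cL_z$ is generated by its space of sections $V_z$, which is the irreducible representation of highest weight $z$. Its fibre at $\mathfrak b$ is therefore an $\alpha$-equivariant quotient of $V_z/\xi_-V_z$.

On $V_z/\xi_-V_z$ the eigenvalues of $\xi_0$ are non-negative. The weight $z$ is a non-negative combination of the simple roots of $\check G$, and the sum of the coefficients is $\kappa/2$. Since the weights of $V_z$ lie in the convex hull of $Wz$, the eigenvalues of $c$ on $V_z$ have absolute value at least $p^{-\eta\kappa/2}$. It follows that $|\zeta_C|\ge p^{-\eta\kappa/2}$.

Now $r_C(e^z)=\zeta_C\exp c_1(\cL_z|_C)$, whence $(r_C(e^z)-\zeta_C)^{\dim C+1}=0$. Let $R_0(Z)$ be the product of the polynomials $(Z-\zeta_C)^{\dim C+1}$ over the components on which the vector field has a zero. By \eqref{lef}, $\Lambda_\alpha(\theta R_0(e^z))=0$ for all $\theta$.

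Each $C$ is a flag variety of the connected centralizer of $\alpha$, so its Euler characteristic is at least $\dim C+1$. These Euler characteristics add up to $|W|$. Thus $\deg R_0\le d$, and we may take $R=(Z-1)^{d-\deg R_0}R_0$.
\end{proof}

\begin{proposition}\label{recur}
Let $\phi$ be a bounded continuous function on $X$ which is a Hecke eigenfunction at the good prime $p$. Assume that its Satake parameter is of Arthur type up to $\eta$, and let $R$ be as in Lemma \ref{koszul}. Then the pull-back of $\phi$ to $Y$ satisfies $R(s_p^*)\phi=0$.
\end{proposition}

\begin{proof}
We may assume that $\|\phi\|_2=1$. The matrix coefficient of $\phi$ under $G(\Qz_p)$ is the spherical function $\omega_\alpha$. So $\phi$ generates an irreducible unitary representation $\pi$ of $G(\Qz_p)$.

Let $U_B$ be the unipotent radical of $B$, and let $I\subset K_p$ be the Iwahori subgroup containing $U_B(\Zz_p)$. We use the Bernstein presentation of the Iwahori--Hecke algebra $\cH_I$, see \cite{HKP}. It contains $\cA$ as a subalgebra. For dominant $\lambda$, the element $e^\lambda$ acts on the finite-dimensional space $\pi^I$ by the invertible operator
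\begin{equation}\label{theta}
\delta_B(\lambda(p))^{-1/2}\int_{U_B(\Zz_p)}\pi(u\lambda(p))\,du.
\end{equation}
Moreover $e_{K_p}\cH_I=e_{K_p}\cA$, where $e_{K_p}$ is the idempotent of $K_p$.

Macdonald's formula \cite[Theorem 4.2]{Cas} says that, for dominant $\lambda$,
$$
\langle e^\lambda\phi,\phi\rangle=\delta_B(\lambda(p))^{-1/2}\omega_\alpha(\lambda(p))=Q^{-1}\Lambda_\alpha(e^\lambda),
$$
where $Q>0$ is a constant. Put $\psi=R(e^z)\phi$. By Lemma \ref{koszul} we get $\langle e^\lambda\psi,\phi\rangle=0$ for all dominant $\lambda$. The inverse of an invertible operator on $\pi^I$ is a polynomial in that operator, so $\langle\theta\psi,\phi\rangle=0$ for all $\theta\in\cA$. Choose $\theta$ with $e_{K_p}R(e^z)^*=e_{K_p}\theta$. Then
$$
\|\psi\|^2=\langle R(e^z)^*\psi,\phi\rangle=\langle\theta\psi,\phi\rangle=0.
$$
Since $\psi$ is continuous, it vanishes everywhere.

Finally, $z_p$ centralizes $U_B\cap M$. For $\lambda=z$ the operator \eqref{theta} is therefore $p^{\kappa/2}\int_{U(\Zz_p)}\pi(uz_p)\,du$. Comparing with \eqref{sp} we find $(R(s_p^*)\phi)(gbk)=\psi(gb)=0$.
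\end{proof}

\section{Decay of the mass in the cusps}\label{decay}

We now combine the recurrences at many primes. The tool is the following estimate.

\begin{theorem}\label{twist}
Let $S$ be a finite set of primes. Let $A_p$, $p\in S$, be contractions on a Hilbert space such that $A_p$ commutes with $A_l$ and $A_l^*$ for $l\neq p$. Let $0<r\le1$, and let $a_{p,1},\dots,a_{p,d}$ be complex numbers of absolute value at least $r$. For $\tau\in\Rz$ put
$$
R_{p,\tau}=\prod_{j=1}^d\frac{A_p-p^{-i\tau}a_{p,j}}{1+|a_{p,j}|}.
$$
Let $0<\tau_0\le1$, and assume that $\tau_0\log p\le2\pi$ for all $p\in S$. Then there is $\tau\in[0,\tau_0]$ such that all unit vectors $v,v'$ satisfy
$$
|\langle v,v'\rangle|\le\exp\Big(-\frac{|S|}{2}\Big(\frac{\tau_0r}{80d^2}\Big)^{2d^2}\Big)+\sum_{p\in S}\big(\|R_{p,0}v\|+\|R_{p,\tau}v'\|\big).
$$
\end{theorem}

The proof is given in Appendix \ref{app}.

\begin{remark}
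Take $d=1$ and $a_{p,1}=p^{-\nu/2}$ with $\nu>0$. Let the $A_p$ be the adjoints of the shifts on the $\ell^2$-space of the semigroup generated by $S$. If $v$ and $v'$ are the unit vectors annihilated by all $R_{p,0}$ and all $R_{p,\tau}$ respectively, then
$$
|\langle v,v'\rangle|=\prod_{p\in S}\frac{1-p^{-\nu}}{|1-p^{-\nu-i\tau}|}.
$$
Quotients of this kind, with a class character in place of $p^{-i\tau}$, are estimated in the appendix of \cite{CDL}. The vectors to which we apply Theorem \ref{twist} will not be tensor products.
\end{remark}

Let $0<\sigma<1$ and $x_0\ge3$. We call a set $\cS$ of good primes \emph{$(\sigma,x_0)$-large} if, for every $x\ge x_0$, it has at least $x^\sigma$ elements not exceeding $x$. We put
$$
\delta=\frac{\sigma}{8d^2}.
$$

\begin{proposition}\label{onecusp}
Let $\cS$ be $(\sigma,x_0)$-large, and let $\phi$ be a bounded measurable function on $Y$. Assume that, for each $p\in\cS$, the function $\phi$ is right $K_p$-invariant and satisfies
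$$
\prod_{j=1}^d(s_p^*-\zeta_{p,j})\,\phi=0\qquad\text{with }|\zeta_{p,j}|\ge p^{-\delta}.
$$
Then there is a constant $C$, depending only on $d$ and $\sigma$, such that
$$
\int_{h>t}|\phi|^2\le x_0^C\,e^{-\delta t}\int_{h>0}|\phi|^2\qquad\text{for all }t\ge0.
$$
\end{proposition}

\begin{proof}
For integers $j\ge0$ let $m(j)$ be the integral of $|\phi|^2$ over $\{j<h\le j+1\}$. We may assume that not all $m(j)$ vanish. Put $L=\log x_0\ge1$ and consider the convex weight
$$
\Psi(t)=2\delta\big(t-\sqrt{L(t+L)}\big),\qquad t\ge0.
$$
It satisfies $\delta\le\Psi'<2\delta$ and $\Psi''(t)=\frac\delta2\sqrt L\,(t+L)^{-3/2}$.

By Lemma \ref{height} (c) we have $m(j)\le\|\phi\|_\infty^2e^{-j}$. Since $2\delta\le\frac14$, the sequence $e^{\Psi(j)}m(j)$ attains its maximum at some $j=N$. We claim that $N\le JL$ for a constant $J$ depending only on $d$ and $\sigma$. Granting this, we obtain
$$
m(j)\le e^{\Psi(N)-\Psi(j)}m(N)\le x_0^{2\delta J}e^{-\delta j}\int_{h>0}|\phi|^2,
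$$
and the proposition follows by summing over $j\ge\lfloor t\rfloor$.

Assume then that $N>JL$, with $J$ large. Put
$$
\nu=\Psi'(N),\qquad x=x_0N^{(4d^2+2)/\sigma},\qquad S=\{p\in\cS:p\le x\}.
$$
For $J$ large we have
\begin{equation}\label{logx}
d\log x\le N/4-1.
\end{equation}
Consider the vectors
$$
g_\tau=1_{(N/2,\,3N/2]}(h)\,e^{(\nu/2+i\tau)(h-N)}\phi\ \in\ \cH,\qquad \tau\in\Rz.
$$
They all have the same norm, and $\|g_0\|^2\ge m(N)>0$. On their support $|h-N|\le N/2$. Hence
\begin{equation}\label{close}
|\langle g_0,g_\tau\rangle|\ge\cos(\tfrac12)\,\|g_0\|^2\ge\tfrac78\|g_0\|^2\qquad\text{for }0\le\tau\le1/N.
\end{equation}

We show next that $g_\tau$ has very little mass near the ends of the window. If $0\le j\le2N$ and $|j-N|\ge N/4$, Taylor's formula gives
$$
\Psi(j)-\Psi(N)-\nu(j-N)\ge\frac\delta4\sqrt L\,(3N)^{-3/2}\frac{N^2}{16}\ge\frac{\delta\sqrt{LN}}{400}.
$$
By the choice of $N$, it follows for such $j$ that
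$$
\int_{j<h\le j+1}e^{\nu(h-N)}|\phi|^2\le 2e^{\nu(j-N)}m(j)\le2m(N)\,e^{-\delta\sqrt{LN}/400}.
$$
Let $g_\tau^\partial$ be the restriction of $g_\tau$ to the set where $h$ is within $d\log x$ of $N/2$ or of $3N/2$. By \eqref{logx}, the support of $g_\tau^\partial$ is covered by at most $3N$ of the shells just considered. Thus
\begin{equation}\label{edge}
\|g_\tau^\partial\|\le\sqrt{6N}\,e^{-\delta\sqrt{LN}/800}\,\|g_0\|.
\end{equation}

We will apply Theorem \ref{twist} with
$$
A_p=s_p^*,\qquad a_{p,j}=p^{-\nu/2}\zeta_{p,j},\qquad r=x^{-2\delta},\qquad\tau_0=1/N.
$$
Its hypotheses hold by Lemma \ref{iso} and \eqref{logx}. Lemma \ref{iso} (c) gives $s_p^*(e^{wh}\Phi)=p^{-w}e^{wh}s_p^*\Phi$ for $w\in\Cz$. So the recurrence for $\phi$ becomes
$$
R_{p,\tau}\big(e^{(\nu/2+i\tau)(h-N)}\phi\big)=0.
$$
The value of $R_{p,\tau}\Phi$ at a point $y$ involves only values of $\Phi$ at heights in the interval $[h(y)-d\log p,\,h(y)]$. If this interval lies inside the window $(N/2,3N/2]$, or is disjoint from it, then $(R_{p,\tau}g_\tau)(y)=0$. Otherwise $(R_{p,\tau}g_\tau)(y)=(R_{p,\tau}g^\partial_\tau)(y)$. Since $R_{p,\tau}$ is a contraction, we get
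$$
\|R_{p,\tau}g_\tau\|\le\|g_\tau^\partial\|\qquad\text{for all }p\in S\text{ and all }\tau.
$$

We have $x^\sigma\le|S|\le x$ and $r^{2d^2}=x^{-\sigma/2}$. Hence $|S|\,r^{2d^2}\ge x^{\sigma/2}\ge N^{2d^2+1}$. Theorem \ref{twist}, together with \eqref{close} and \eqref{edge}, now yields
$$
\frac78\le\exp\Big(-\frac{N}{2(80d^2)^{2d^2}}\Big)+2\,e^LN^{(4d^2+2)/\sigma}\sqrt{6N}\,e^{-\delta\sqrt{LN}/800}.
$$
Since $N>JL\ge J$, we have $\sqrt{LN}\ge\frac12(\sqrt J\,L+\sqrt N)$. Both terms on the right are therefore less than $\frac14$ once $J$ is large in terms of $d$ and $\sigma$. This contradiction proves the claim.
\end{proof}

Note that the boundedness of $\phi$ was needed only for the existence of $N$. The size of $\|\phi\|_\infty$ does not enter the result. Recall also that every cusp form is bounded.

\begin{theorem}\label{main}
Let $G$ be a connected semisimple isotropic group over $\Qz$, and let $0<\sigma<1$. There are constants $\eta,\delta',C>0$ with the following property.

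Let $\cS$ be a $(\sigma,x_0)$-large set of good primes. Let $\phi$ be a bounded continuous function on $X$ which, at each $p\in\cS$, is a Hecke eigenfunction with Satake parameter of Arthur type up to $\eta$. Then
$$
\int_{X\setminus X_t}|\phi|^2\le x_0^C\,e^{-\delta't}\int_X|\phi|^2\qquad\text{for all }t\ge0.
$$
\end{theorem}

\begin{proof}
Choose $\eta$ so that $\eta\kappa/2\le\delta$ for each of the finitely many $\beta\in\Delta$. By Proposition \ref{recur}, the pull-back of $\phi$ to each $Y$ satisfies the hypothesis of Proposition \ref{onecusp}. By Lemma \ref{height} (b) we have $\int_{h>0}|\phi|^2\le\int_X|\phi|^2$.

For $t\ge t_1$ the assertion now follows from Lemma \ref{height} (d), by summing over $\beta$. We may take $\delta'=\delta/\max_\beta\langle\beta,z\rangle$. For $t<t_1$ it holds after increasing $C$.
\end{proof}

\begin{corollary}\label{tight}
Let $(\phi_j)$ be a sequence of functions of $L^2$-norm one which satisfy the hypothesis of Theorem \ref{main} with the same $\sigma$ and $x_0$. Then every weak-$*$ limit of the measures $|\phi_j|^2dx$ is a probability measure.

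In particular, suppose that the cuspidal representations of $G(\Az)$ satisfy the Ramanujan--Arthur conjecture at good primes. Then there is no escape of mass for cuspidal Hecke eigenforms on any congruence quotient of $G$.
\end{corollary}

\begin{proof}
The sets $X_t$ are compact, so the measures form a tight family. For the second assertion let $\cS$ be the set of good primes not dividing the level.
\end{proof}

\section{Siegel modular forms}\label{sie}

In this section $G$ is $\Sp_{2n}$ or the split group $\SO_{2n+1}$ over $\Qz$, so that almost all primes are good. The standard representation of $\check G$ has dimension $2n+1$ or $2n$ respectively. We call an infinitesimal character \emph{regular algebraic} if it is that of a finite-dimensional algebraic representation of $G$. Its eigenvalues in the standard representation are then distinct. They are all integers in the first case, and all in $\frac12+\Zz$ in the second.

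We use two known results. The first is Arthur's classification \cite[Theorem 1.5.2]{Ar}; for the statements about local components see also \cite[\S4.1]{Ta}. A cuspidal representation $\pi$ of $G(\Az)$ has a parameter $\boxplus_i\,\tau_i[d_i]$, where the $\tau_i$ are self-dual cuspidal representations of general linear groups. Its local components satisfy the following.
\begin{itemize}
\item The infinitesimal character of $\pi_\infty$ has eigenvalues $\mu+\frac{d_i-1}{2}-j$. Here $\mu$ runs through the eigenvalues of the infinitesimal character of $\tau_{i,\infty}$, and $0\le j<d_i$.
\item Suppose that $\pi_p$ is unramified and that the $\tau_{i,p}$ are tempered. Then the $\tau_{i,p}$ are unramified, and the Satake parameter of $\pi_p$ is $c\,p^{\xi_0/2}$. In the standard representation, $c$ is the sum of $d_i$ copies of the Satake parameters of the $\tau_{i,p}$. The triple $(\xi_+,\xi_0,\xi_-)$ commutes with $c$ and acts through the irreducible representations of dimensions $d_i$.
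\end{itemize}
The second result is the Ramanujan conjecture for regular algebraic, essentially self-dual cuspidal representations of $\GL_m(\Az)$. Such a representation is essentially tempered at every finite place; see \cite{Cl}, \cite{Ca} and \cite[Theorem 2.1.1]{BL}.

\begin{lemma}\label{ram}
Let $\pi$ be a cuspidal representation of $G(\Az)$ with regular algebraic infinitesimal character. At each prime where $\pi$ is unramified, its Satake parameter is of Arthur type up to $0$.
\end{lemma}

\begin{proof}
For each $i$, the numbers $\mu$ are distinct, and they lie either all in $\Zz$ or all in $\frac12+\Zz$. Hence $\tau_i$ or $\tau_i\otimes|\det|^{1/2}$ is regular algebraic and essentially self-dual. As $\tau_i$ is unitary, each $\tau_{i,p}$ is tempered. So the eigenvalues of $c$ have absolute value one.
\end{proof}

We write $\omega(q)$ for the number of prime factors of $q$.

\begin{theorem}\label{classical}
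There are constants $C,\delta'>0$, depending only on $G$, with the following property. Let $q\ge1$. Let $\phi$ be a cusp form on $X$ which has regular algebraic infinitesimal character and is a Hecke eigenfunction at all primes not dividing $q$. Then
$$
\int_{X\setminus X_t}|\phi|^2\le(2+\omega(q))^C\,e^{-\delta't}\int_X|\phi|^2\qquad\text{for all }t\ge0.
$$
\end{theorem}

\begin{proof}
The form $\phi$ is a finite sum of vectors in irreducible cuspidal representations. These have the same infinitesimal character as $\phi$, and the same Satake parameters at the primes not dividing $q$. So Lemma \ref{ram} applies at these primes. By Chebyshev's estimate, the good primes not dividing $q$ form a $(\frac12,x_0)$-large set with $x_0=O((2+\omega(q))^2)$. Now apply Theorem \ref{main}.
\end{proof}

Let $\mathbb H_n$ be the Siegel upper half space and $d\mu$ its invariant measure. Let $\Gamma(q)\subset\Sp_{2n}(\Zz)$ be the principal congruence subgroup of level $q$. For $Z\in\mathbb H_n$ put
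$$
\operatorname{ht}(Z)=\sup_{\gamma\in\Sp_{2n}(\Zz)}\det\operatorname{Im}(\gamma Z).
$$
On Siegel's fundamental domain this equals $\det\operatorname{Im}Z$. The sets $\{\operatorname{ht}\le T\}$ are compact in $\Gamma(q)\bs\mathbb H_n$. A non-zero holomorphic cusp form $F$ of weight $k$ for $\Gamma(q)$ defines a probability measure $\mu_F$ on $\Gamma(q)\bs\mathbb H_n$, proportional to
$$
|F(Z)|^2(\det\operatorname{Im}Z)^k\,d\mu(Z).
$$

\begin{theorem}\label{siegel}
Let $n\ge1$. There are constants $C,\delta_n>0$, depending only on $n$, with the following property. Let $F$ be a holomorphic Siegel cusp form of degree $n$ and weight $k>n$ for $\Gamma(q)$, which is an eigenfunction of the Hecke operators at all primes not dividing $q$. Then
$$
\mu_F\{\operatorname{ht}>T\}\le(2+\omega(q))^C\,T^{-\delta_n}\qquad\text{for all }T\ge1.
$$
In particular, for fixed $n$ and $q$, every weak-$*$ limit of the measures $\mu_F$ as $k\to\infty$ is a probability measure.
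\end{theorem}

\begin{proof}
By strong approximation, $F$ corresponds to a cusp form $\phi$ on $\Sp_{2n}(\Qz)\bs\Sp_{2n}(\Az)$, and $\mu_F$ is the image of $|\phi|^2dx/\|\phi\|_2^2$. The infinitesimal character of $\phi$ is $(k-1,\dots,k-n)$. This is regular algebraic for $k>n$, so Theorem \ref{classical} applies.

The functions $Z\mapsto\log\det\operatorname{Im}(\gamma Z)$ are Lipschitz for the invariant metric, with a constant independent of $\gamma$. Hence $\log\operatorname{ht}$ is Lipschitz. It follows that $\log\operatorname{ht}\le C_1(1+t)$ on $X_t$, where $C_1$ depends only on $n$. If $\log T\ge C_1$, we take $t=C_1^{-1}\log T-1$ in Theorem \ref{classical}. For smaller $T$ the bound holds after increasing $C$.
\end{proof}

\begin{remark}
The same proof applies to vector-valued forms of weight $k_1\ge\dots\ge k_n>n$. No distinction is made between lifts and non-lifts. To prove the conjecture of \cite{CL} for Hecke eigenforms, it now suffices to show that every limit measure is a multiple of $\mu$.
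\end{remark}

\appendix

\section{An estimate for twisted Euler products}\label{app}

\begin{proof}[Proof of Theorem \ref{twist}]
Put $\ve=\tau_0/(10d^2)$. We say that $\tau$ \emph{separates} at $p$ if
$$
\Big|\frac{a_{p,j}}{|a_{p,j}|}-p^{-i\tau}\frac{a_{p,k}}{|a_{p,k}|}\Big|\ge\ve\qquad\text{for all }j,k.
$$
As $\tau$ runs through $[0,\tau_0]$, the point $p^{-i\tau}$ goes round the circle at most once. So, for given $p$, $j$ and $k$, the inequality fails on a set of measure at most $\pi\ve/\log2<5\ve$. For each $p$, the separating $\tau$ therefore fill at least half of $[0,\tau_0]$. By averaging, there is a $\tau\in[0,\tau_0]$ which separates at $|S|/2$ or more of the primes in $S$. We fix such a $\tau$.

We need the following lemma, whose proof is given below.

\begin{lemma}\label{bezout}
If $\tau$ separates at $p$, then
$$
\tfrac12\big(R_{p,0}^*R_{p,0}+R_{p,\tau}^*R_{p,\tau}\big)\ge(\ve r/8)^{2d^2}.
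$$
\end{lemma}

Define
$$
B_p=1-\tfrac12\big(R_{p,0}^*R_{p,0}+R_{p,\tau}^*R_{p,\tau}\big).
$$
The operators $R_{p,0}$ and $R_{p,\tau}$ are contractions, so $0\le B_p\le1$. By the lemma,
\begin{equation}\label{prod}
\Big\|\prod_{p\in S}B_p\Big\|\le\exp\Big(-\frac{|S|}2\Big(\frac{\ve r}{8}\Big)^{2d^2}\Big).
\end{equation}

Let $D_p$ be the product of the $B_l$ with $l\in S$ and $l<p$. It is a contraction which commutes with $A_p$, and
$$
1-\prod_{p\in S}B_p=\sum_{p\in S}(1-B_p)D_p.
$$
For unit vectors $v,v'$ we have
$$
\langle(1-B_p)D_pv,v'\rangle=\tfrac12\langle D_pR_{p,0}v,R_{p,0}v'\rangle+\tfrac12\langle R_{p,\tau}D_pv,R_{p,\tau}v'\rangle.
$$
This is at most $\|R_{p,0}v\|+\|R_{p,\tau}v'\|$ in absolute value. Summing over $p$ and using \eqref{prod}, we obtain the theorem.

It remains to prove Lemma \ref{bezout}. Let $f$ and $g$ be contractions which are polynomials in $A_p$, and let $\ell\ge2$. We say that the pair $(f,g)$ has constant $\ell$ if
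$$
\|v\|\le\tfrac\ell2\big(\|fv\|+\|gv\|\big)\qquad\text{for all }v.
$$
Suppose that $(f,g)$ has constant $\ell$ and $(f',g)$ has constant $\ell'$. Applying the second inequality to $fv$ gives $\|fv\|\le\frac{\ell'}2(\|ff'v\|+\|gv\|)$. We insert this in the first inequality and use $\ell'/2+1\le\ell'$. This shows that $(ff',g)$ has constant $\ell\ell'$. The same argument applies in the second variable.

Now let $a=a_{p,j}$, $b=p^{-i\tau}a_{p,k}$ and $M_0=\max(|a|,|b|)$, so that $M_0\ge r$. Since
$$
\ve\le\Big|\frac a{|a|}-\frac b{|b|}\Big|\le\frac{2|a-b|}{M_0},
$$
the identity $(A_p-b)-(A_p-a)=a-b$ gives
$$
\|v\|\le\frac{2(1+M_0)}{\ve M_0}\Big(\Big\|\frac{A_p-a}{1+|a|}\,v\Big\|+\Big\|\frac{A_p-b}{1+|b|}\,v\Big\|\Big).
$$
The factor in front is at most $4/(\ve r)$. So each pair consisting of a factor of $R_{p,0}$ and a factor of $R_{p,\tau}$ has constant $8/(\ve r)$. It follows that $(R_{p,0},R_{p,\tau})$ has constant $(8/(\ve r))^{d^2}$. Squaring the corresponding inequality, we find
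$$
\|v\|^2\le\tfrac12\Big(\frac8{\ve r}\Big)^{2d^2}\big(\|R_{p,0}v\|^2+\|R_{p,\tau}v\|^2\big),
$$
which is the assertion of the lemma.
\end{proof}

\section{List of notations}

The compact sets $X_t$ are defined in Rc. The space $Y$, the cocharacter $z$, the integer $\kappa$ and the height $h$ are introduced before Lemma \ref{height}; all four depend on the simple root $\beta$. Good primes, the isometries $s_p$ and the Hilbert space $\cH$ are introduced before Lemma \ref{iso}. The integer $d$ is the order of the Weyl group of $\check G$. Parameters of Arthur type, the ring $\cA$ and the functional $\Lambda_\alpha$ are defined at the beginning of section \ref{rec}. For $R_{p,\tau}$ see Theorem \ref{twist}. Large sets of primes and the exponent $\delta$ are defined before Proposition \ref{onecusp}.

\end{document}
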